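\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Rational curves on Fano hypersurfaces via affine linear sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Riedl and Yang that, for a general
hypersurface $X\subset\PP^n$ of degree $d\le n-2$, every Kontsevich space
$\Mbar_{0,0}(X,e)$ is an irreducible local complete intersection stack of
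dimension $e(n-d+1)+n-4$ and every evaluation map $\Mbar_{0,1}(X,e)\to X$ is
flat. The main step is to find, at each point of $X$, an affine linear section
with no polynomial curves of low degree through that point. The same proof gives
the dimension and flatness statements for $d=n-1$, the remaining case of the
flatness conjecture of Coskun, Harris and Starr.
\end{abstract}

\section{Introduction}

Much of the geometry of a Fano variety is carried by its rational curves. On how
many parameters do they depend? Do the curves of a given degree form a single
family? For curves through a general point, deformation theory answers the first
question. It does not rule out unexpectedly large families through special
points, and controlling these is the main difficulty in describing the whole
moduli space.

We study these questions for general hypersurfaces over an algebraically closed
field $k$ of characteristic $0$. Riedl and Yang \cite{RY} answered both for
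hypersurfaces of degree $d\le n-2$ in $\PP^n$. Our purpose is to give a simpler
proof of their theorem, in which the special points are handled by an elementary
argument about polynomials. The dimension count also covers $d=n-1$ at no extra
cost.

\section{Earlier work on rational curves}

The starting point is the following conjecture of Coskun, Harris and Starr (see
\cite{CS}), which we give in the form considered in \cite{RY}.

\begin{conjecture}
\label{CHS}
If $X\subset\PP^n$ is a general hypersurface of degree $d\le n-1$, then
$\dim\Mbar_{0,0}(X,e)=e(n-d+1)+n-4$, and $\ev:\Mbar_{0,1}(X,e)\to X$ is flat of
relative dimension $e(n-d+1)-2$.
\end{conjecture}

Harris, Roth and Starr \cite{HRS} proved this for $d<\frac{n+1}{2}$. They used
Bend-and-Break to reduce the conjecture to finitely many degrees $e$, and in
their range only lines remain to be checked. Beheshti and Kumar \cite{BK} treated
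conics and reached $d$ up to about $\frac{2n}{3}$. Riedl and Yang \cite{RY}
proved the conjecture, together with irreducibility, for $d\le n-2$. Tseng
\cite{Tseng} streamlined their argument and extended the flatness statement to
$d=n-1$ for $e$ up to about $\frac{2-\sqrt2}{2}n$. As far as we know, the case
$d=n-1$ has remained open for arbitrary $n$ and $e$. A recent application of the
Riedl--Yang theorem to curves of higher genus appears in \cite{JLR}.

We prove the following. For $d\le n-2$ it is the main theorem of \cite{RY}.

\begin{theorem}
\label{main}
Let $1\le d\le n-1$. There is a dense open set of degree $d$ hypersurfaces
$X\subset\PP^n$ for which the following hold for all $e\ge1$ simultaneously.
\begin{enumerate}
\item The stack $\Mbar_{0,0}(X,e)$ is a local complete intersection of pure
dimension $e(n-d+1)+n-4$. The map $\ev:\Mbar_{0,1}(X,e)\to X$ is flat, and all
its fibers have dimension $e(n-d+1)-2$.
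\item If $d\le n-2$, then $\Mbar_{0,0}(X,e)$ is irreducible.
\end{enumerate}
\end{theorem}

The hard degrees are the low ones, where $X$ has too few curves through a point
for Bend-and-Break to apply. In \cite{RY} and \cite{Tseng}, curves are made to
break by moving $X$ in a complete family. This requires a theory of curves on
singular hypersurfaces. It also loses codimension at each value of $e$, and the
total loss has to be weighed against an estimate for lines. Irreducibility is
then obtained by specializing to configurations of lines.

Our proof needs none of these steps, because it does not break curves of low
degree. We write a curve through $p$ as a vector-valued polynomial
$p+a_1t+\cdots+a_et^e$. These polynomials form a weighted cone, so to bound their
dimension it is enough to find one $d$-dimensional subspace $W$ such that no
nonconstant solution has all its $a_i$ in $W$. An induction on $d$ shows that
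such a $W$ exists unless the Taylor expansion of $X$ at $p$ lies in a set of
codimension at least $n$. Since $\dim X=n-1$, a general $X$ has no such point.
For irreducibility, we observe that the same cone is normal when $p$ is general.

Section \ref{background} sets up the polynomial description of curves, and
Section \ref{reduction} gives the reduction to bounded degree. The new argument
is in Section \ref{barren}. We deduce Theorem \ref{main} in Section
\ref{proofSection}.

\section{Acknowledgements}

Several ingredients are taken from earlier work. The induction in Section
\ref{reduction}, and the passage from fiber dimensions to flatness, are due to
Harris, Roth and Starr \cite{HRS}. Lemma \ref{bend} is a form of Mori's
Bend-and-Break \cite{Mori}. The spaces of polynomials are pointed versions of
the quasi-map spaces used by Givental \cite{Givental} and in the circle method
\cite{BV}.

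Proposition \ref{codim} is modeled on the count of lines through a point in
\cite{HRS, RY}, which also adds one Taylor term at a time and meets the same
binomial coefficients. Riedl and Yang used linear sections through a point to
bound codimensions in \cite{RY2}, and our monomial argument is an elementary
relative of Green's hyperplane restriction theorem \cite{Green}. Proving a
complete intersection irreducible by bounding its singular locus is a classical
device; see \cite{Hartshorne}.

\section{Background on stable maps and polynomial curves}
\label{background}

Throughout, $X=V(F)\subset\PP^n$ is a smooth hypersurface of degree $d\le n-1$,
and
\[ r=n-d+1\ge2 .\]
We use the following standard facts about stable maps of degree $e\ge1$
\cite{Kontsevich, BM, FP}.
\begin{itemize}
\item[(K1)] $\Mbar_{0,m}(\PP^n,e)$ is a smooth proper Deligne--Mumford stack of
dimension $(e+1)(n+1)+m-4$. The maps with reducible domain form a divisor. This
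divisor therefore meets any irreducible closed subset in codimension at most one,
if it meets it at all.
\item[(K2)] $\Mbar_{0,m}(X,e)$ is the zero locus in $\Mbar_{0,m}(\PP^n,e)$ of a
section of a vector bundle of rank $ed+1$.
\item[(K3)] The forgetful map $\Mbar_{0,m+1}(X,e)\to\Mbar_{0,m}(X,e)$ is the
universal curve. In particular, it is surjective with one-dimensional fibers.
\end{itemize}
For irreducibility we also need one fact from deformation theory.
\begin{itemize}
\item[(D)] For each $e$ there is a dense open set of points $p\in X$ such that
every degree $e$ morphism $\phi:\PP^1\to X$ with $\phi(0)=p$ is free, that is,
$H^1(\PP^1,\phi^*T_X\otimes\mathcal{O}_{\PP^1}(-1))=0$. The scheme of such
morphisms is then smooth. See \cite[II.1.7, II.3.10 and II.3.11]{Kollar}.
\end{itemize}

For $p\in X$, let $M_e(p)$ be the fiber of $\ev:\Mbar_{0,1}(X,e)\to X$ over $p$.
Let $M_e^\circ(p)$ be the open part where the domain is irreducible, and let
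$\partial M_e(p)$ be its complement.

Choose a vector in $k^{n+1}$ representing $p$, and call it $p$ as well. The
polynomials
\[ x(t)=p+a_1t+\cdots+a_et^e,\qquad a_i\in k^{n+1}, \]
form an affine space $A_e$ of dimension $e(n+1)$. Let $Z_e(p)\subset A_e$ be the
subscheme where $F(x(t))=0$. It is cut out by the $ed$ coefficients of
$t,\dots,t^{ed}$, so each of its components has dimension at least $er$. The
action $x(t)\mapsto x(\lambda t)$ of $\mathbb{G}_m$ preserves each component.
Letting $\lambda\to0$, we see that
\begin{equation}
\label{cone}
\text{every irreducible component of $Z_e(p)$ contains the constant polynomial $p$.}
\end{equation}

Let $Z_e^\circ(p)\subset Z_e(p)$ be the open subscheme where $a_e\neq0$ and the
coordinates of $x(t)$ have no common root. This is the scheme of degree $e$
morphisms $\PP^1\to X$ sending $0$ to $p$. The two-dimensional group
$G=\operatorname{Aut}(\PP^1,0)$ acts on it with finite stabilizers by
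\begin{equation}
\label{action}
x(t)\longmapsto(1+ct)^e\,x\!\left(\frac{\lambda t}{1+ct}\right)
=p+(\lambda a_1+ecp)\,t+\cdots ,
\end{equation}
and the quotient stack is $M_e^\circ(p)$. In particular,
\begin{equation}
\label{minus2}
\dim M_e^\circ(p)=\dim Z_e^\circ(p)-2 .
\end{equation}

In these coordinates, the version of Bend-and-Break that we need has a quick
proof.

\begin{lemma}
\label{bend}
An irreducible closed subset $T\subset M_e(p)$ disjoint from $\partial M_e(p)$
has dimension at most $n$.
\end{lemma}
\begin{proof}
Fix a linear form $\ell$ with $\ell(p)=1$, and call $x$ normalized if
$\ell(a_1)=0$. Applying \eqref{action} with $\lambda=1$ and $c=-\ell(a_1)/e$
normalizes any $x$. Two normalized polynomials lie in the same $G$-orbit exactly
when they differ by a rescaling $t\mapsto\lambda t$. So normalization defines a
morphism, injective on points, from $M_e^\circ(p)$ to the weighted projective
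space $(A_e\setminus\{p\})/\mathbb{G}_m$. Since $T$ is proper, its image is a
closed subvariety of dimension $\dim T$. The $n+1$ coordinates of $a_e$ have no
common zero on this image, so $\dim T\le n$.
\end{proof}

\section{Reduction to curves of bounded degree}
\label{reduction}

The next statement is the induction of Harris, Roth and Starr, with a crude bound
in place of their threshold degree. It is the reason that one open set of
hypersurfaces works for all $e$.

\begin{proposition}
\label{induction}
Suppose that $\dim Z_e(p)\le er$ for all $p\in X$ and all $1\le e\le n$. Then for
all $p\in X$ and all $e\ge1$,
\[ \dim\partial M_e(p)\le er-3\qquad\text{and}\qquad\dim M_e(p)\le er-2 .\]
\end{proposition}
\begin{proof}
We use induction on $e$, treating all points together. Cut a stable map in
$\partial M_e(p)$ at a node. This gives a two-pointed stable map $u$, whose first
point goes to $p$, and a one-pointed stable map $v$. A constant stable map of
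genus $0$ needs three marked points, so $u$ and $v$ have positive degrees $e_1$
and $e_2$, with $e_1+e_2=e$. In particular, $\partial M_1(p)$ is empty.

By induction and (K3), $u$ varies in a family of dimension at most $e_1r-1$. Once
$u$ is fixed, $v$ lies in $M_{e_2}(q)$, where $q$ is the image of the second point
of $u$. This space has dimension at most $e_2r-2$ by induction. Adding, we get
$\dim\partial M_e(p)\le er-3$.

Now let $T$ be a component of $M_e(p)$. If $T$ meets $\partial M_e(p)$, then
$\dim T\le er-2$ by (K1). Otherwise $T\subset M_e^\circ(p)$. For $e\le n$ the
hypothesis and \eqref{minus2} give $\dim T\le er-2$. For $e>n$, Lemma \ref{bend}
gives $\dim T\le n\le er-2$.
\end{proof}

\section{Barren polynomials}
\label{barren}

In this section we verify the hypothesis of Proposition \ref{induction} for a
general hypersurface. For a finite-dimensional vector space $W$, let $P_j(W)$ be
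the space of polynomial functions on $W$ that have degree at most $j$ and vanish
at the origin.

\begin{definition}
A polynomial $f\in P_j(W)$ is \emph{barren} if the only curve
\[ w(t)=w_1t+\cdots+w_nt^n,\qquad w_i\in W, \]
for which $f(w(t))$ is identically zero is $w=0$.
\end{definition}

The example to keep in mind is $(1+y_1)\cdots(1+y_j)-1$ on $k^j$. It is barren
because the units of $k[t]$ are constant.

\begin{lemma}
\label{open}
The barren polynomials form an open subset of $P_j(W)$.
\end{lemma}
\begin{proof}
Nonzero curves $w$, taken up to $t\mapsto\lambda t$, form a weighted projective
space $Q$. The pairs $(f,[w])$ with $f(w(t))=0$ form a closed subset of
$P_j(W)\times Q$. Its projection to $P_j(W)$ is closed because $Q$ is proper.
\end{proof}

The next lemma lets us raise the degree and the number of variables by one,
without changing the terms already chosen.

\begin{lemma}
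\label{extend}
Let $j\ge1$, let $W'\subset W$ be a linear subspace of codimension one, and let
$g\in P_{j-1}(W)$ be such that $g|_{W'}$ is barren. Then there is a homogeneous
form $h$ of degree $j$ on $W$ such that $g+h$ is barren.
\end{lemma}
\begin{proof}
Choose linear coordinates $(z,y)$ on $W$, with $y$ a single coordinate and
$W'=\{y=0\}$. Put
\[ h(z,y)=y^j\bigl(1-g(z/y,1)\bigr). \]
Since $\deg g\le j-1$, this is a form of degree $j$ divisible by $y$. So $f=g+h$
satisfies
\[ f(z,1)=1\qquad\text{and}\qquad f(z,0)=g(z,0). \]
Suppose $f$ vanishes on a curve $w(t)=(z(t),y(t))$ as in the definition. By the
first identity, the polynomial $y(t)$ never takes the value $1$. It is therefore
constant, equal to $y(0)=0$. By the second identity $g(z(t),0)=0$, and so
$z(t)=0$ because $g|_{W'}$ is barren.
\end{proof}

Write $P_j=P_j(k^n)$, and define
\[ B_j=\{f\in P_j \mid f|_W\text{ is not barren for any $j$-dimensional linear
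subspace } W\subset k^n\}. \]
This set is stable under $\GL_n$, and it is closed by Lemma \ref{open}.

\begin{proposition}
\label{codim}
For $0\le j\le n-1$, every irreducible component of $B_j$ has codimension at
least $n$ in $P_j$.
\end{proposition}
\begin{proof}
We use induction on $j$. The set $B_0$ is empty, since the zero space contains no
nonzero curve. Let $j\ge1$ and let $B$ be a component of $B_j$. It is stable under
the connected group $\GL_n$. Let $\tau:P_j\to P_{j-1}$ be the linear surjection
that discards the terms of degree $j$. If $\tau(B)\subset B_{j-1}$, we are done by
induction. So assume there are $f_0\in B$ and a $(j-1)$-dimensional subspace $W'$
on which $\tau(f_0)$ is barren.

Let $y_1,\dots,y_n$ be the coordinates on $k^n$. For each $j$-element subset
$I\subset\{1,\dots,n\}$, set
\[ W_I=\{y_i=0\text{ for all }i\notin I\},\qquad y^I=\prod_{i\in I}y_i,\qquad
C_I=\overline{\{f|_{W_I} \mid f\in B\}}\subset P_j(W_I). \]
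The set $C_I$ is stable under $\GL(W_I)$. By Lemma \ref{open}, it contains no
barren polynomial.

We claim that $C_I+ky^I\not\subset C_I$. To see this, consider
\[ L=\{h\in P_j(W_I) \mid C_I+kh\subset C_I\}, \]
which is a linear subspace stable under $\GL(W_I)$. Suppose $y^I\in L$. Then $L$
contains all products of $j$ independent linear forms. Being closed, it contains
all products of $j$ linear forms, and hence all forms of degree $j$. After moving
$f_0$ and $W'$ by an element of $\GL_n$, we may assume $W'\subset W_I$. Lemma
\ref{extend}, applied to $\tau(f_0)|_{W_I}$, now gives a barren polynomial that
differs from $f_0|_{W_I}\in C_I$ by a form of degree $j$. This barren polynomial
lies in $C_I$, a contradiction. The claim follows.

The condition $f|_{W_I}+ky^I\subset C_I$ is a closed condition on $f\in B$. It
does not hold on all of $B$, since otherwise taking closures would contradict the
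claim. As $B$ is irreducible, we can choose one $f\in B$ for which it fails for
every $I$. Then each of the sets
\[ \Lambda_I=\{\lambda\in k \mid f|_{W_I}+\lambda y^I\in C_I\} \]
is a proper closed subset of $k$, and so is finite.

The monomial $y^J$ vanishes on $W_I$ for every $j$-element set $J\ne I$. Therefore
\[ f+\sum_J\lambda_Jy^J\in B\quad\Longrightarrow\quad
\lambda_I\in\Lambda_I\text{ for every }I .\]
Thus $B$ meets an affine subspace of $P_j$ of dimension $\binom nj$ in a finite
set. This set is nonempty, as it contains $f$. It follows that
$\codim B\ge\binom nj\ge n$.
\end{proof}

\begin{corollary}
\label{lowDegree}
If $X\subset\PP^n$ is a general hypersurface of degree $d\le n-1$, then
$\dim Z_e(p)\le er$ for all $p\in X$ and all $1\le e\le n$.
\end{corollary}
\begin{proof}
It is enough to treat the points in each of the $n+1$ standard charts, say those
of the form $p=(1,q)$ with $q\in k^n$. Put $f_q(y)=F(1,q+y)$. The map
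$(F,q)\mapsto(f_q,q)$ identifies the pairs satisfying $F(1,q)=0$ with
$P_d\times k^n$. By Proposition \ref{codim}, the pairs with $f_q\in B_d$ form a set
of dimension at most $\dim P_d$. The space of forms $F$ has dimension
$\dim P_d+1$. So for general $F$, we have $f_q\notin B_d$ at every point
$p=(1,q)$ of $X$.

Given such a point, choose a $d$-dimensional subspace $W\subset k^n$ on which
$f_q$ is barren. The conditions $a_1,\dots,a_e\in\{0\}\times W$ define a linear
subspace of $A_e$ of dimension $ed$. Since $e\le n$, barrenness says that this
subspace meets $Z_e(p)$ only at the constant polynomial $p$. By \eqref{cone},
every component of $Z_e(p)$ passes through that point. Hence every component has
dimension at most $e(n+1)-ed=er$.
\end{proof}

\section{Proof of the main theorem}
\label{proofSection}

Let $X$ be smooth and satisfy the conclusion of Corollary \ref{lowDegree}. This
holds on a dense open set of hypersurfaces that does not depend on $e$. By
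Proposition \ref{induction},
\begin{equation}
\label{bounds}
\dim M_e(p)\le er-2\quad\text{and}\quad\dim\partial M_e(p)\le er-3
\qquad\text{for all }p\in X,\ e\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, part 1]
The lines in $X$ through $p$ are defined by $d\le n-1$ equations in $\PP^{n-1}$,
so there is at least one. Taking covers of it shows that every $M_e(p)$ is
nonempty.

By (K1) and (K2), every component of $\Mbar_{0,m}(X,e)$ has dimension at least
\[ (e+1)(n+1)+m-4-(ed+1)=er+n+m-4 .\]
By \eqref{bounds}, $\dim\Mbar_{0,1}(X,e)\le(n-1)+(er-2)=er+n-3$, and then
$\dim\Mbar_{0,0}(X,e)\le er+n-4$ by (K3). So for $m=0$ and $m=1$, the zero locus in
(K2) has pure codimension $ed+1$ in a smooth stack, and it is a local complete
intersection.

In particular, $\Mbar_{0,1}(X,e)$ is Cohen--Macaulay of pure dimension $er+n-3$.
Every component of a fiber of $\ev$ has dimension at least $er-2$, hence exactly
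$er-2$ by \eqref{bounds}. A morphism from an equidimensional Cohen--Macaulay
scheme of finite type over $k$ to a smooth variety is flat if its fiber dimensions
all equal the difference of the two dimensions \cite[Theorem 23.1]{Matsumura}.
Applying this on an \'etale cover shows that $\ev$ is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 2]
Now $r\ge3$. Fix $e$, and take $p$ in the dense open set given by (D), so that
$Z_e^\circ(p)$ is smooth. We first show that $Z_e(p)$ is irreducible.

Let $x\in Z_e(p)\setminus Z_e^\circ(p)$. Write $x=g\,x'$, where $g\in k[t]$ is the
greatest common divisor of the coordinates of $x$, scaled so that $g(0)=1$. Then
$x'\in Z_m^\circ(p)$ for some $0\le m<e$, and $\deg g\le e-m$. Here
$Z_0^\circ(p)$ denotes the single point $p$. By \eqref{minus2} and \eqref{bounds}
we have $\dim Z_m^\circ(p)\le mr$, so
\[ \dim\bigl(Z_e(p)\setminus Z_e^\circ(p)\bigr)\le\max_{0\le m<e}\,(mr+e-m)
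=er-(r-1)\le er-2 .\]
Since also $\dim Z_e^\circ(p)\le er$, the scheme $Z_e(p)$ is a complete
intersection of pure dimension $er$ in $A_e$. It is therefore Cohen--Macaulay, and
we have just seen that it is smooth outside a subset of codimension at least two.
By Serre's criterion \cite[Theorem 23.8]{Matsumura} it is normal. It is connected
by \eqref{cone}, so it is irreducible.

It follows that $Z_e^\circ(p)$ and its quotient $M_e^\circ(p)$ are irreducible. By
part 1, $M_e(p)$ has pure dimension $er-2$, so by \eqref{bounds} none of its
components lies in $\partial M_e(p)$. Thus $M_e(p)$ is irreducible for general $p$.

Finally, $\ev$ is flat, hence open, and $X$ is irreducible. Any two nonempty open
subsets of $\Mbar_{0,1}(X,e)$ therefore both meet a general fiber, and they meet
each other because that fiber is irreducible. So $\Mbar_{0,1}(X,e)$ is
irreducible, and by (K3) so is $\Mbar_{0,0}(X,e)$.
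\end{proof}

\section{Conclusion}

Theorem \ref{main} establishes Conjecture \ref{CHS} in its whole range, and the
proof shows where each bound on $d$ comes from. Flatness rests on the inequality
$\binom nj\ge n$ for $1\le j\le d$, which fails at $d=n$. Irreducibility rests on
the polynomials with base points having codimension $n-d\ge2$. It does fail for
$d=n-1$, where multiple covers of lines can form a separate component
\cite{Tseng}. We have not determined all the components in that case, and we make
no claim about hypersurfaces of degree $d\ge n$.

\end{document}
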